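\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\title{The scaling limit of Ising quadrangulations\\ away from the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that random quadrangulations weighted by the ferromagnetic Ising model converge to the Brownian sphere at every temperature except the critical one. In both phases the quadrangulation contains a giant Boltzmann map, and we show that the two graph distances become proportional. The main tool is a law of large numbers along a geodesic, which we obtain by cutting a neighborhood of the geodesic into slices.
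\end{abstract}

\tableofcontents

\section{Introduction}

Uniform quadrangulations with $n$ faces, with distances rescaled by $n^{-1/4}$, converge to the Brownian sphere \cite{LG13,Mie13}. A basic prediction of two-dimensional quantum gravity is that this geometry survives when the map is coupled to a spin system which is not critical. We prove this prediction for Kazakov's Ising model on random quadrangulations.

A quadrangulation is a rooted planar map whose faces all have degree $4$. A spin configuration $\sigma$ gives a sign to each face, and $\mathrm{mono}(\sigma)$ is the number of edges with the same sign on both sides. For $\nu>1$, let $Q_n$ be the random quadrangulation with $n$ faces such that
\[\P(Q_n=\mathbf q)\ \propto\ \sum_\sigma\nu^{\mathrm{mono}(\sigma)}.\]
This model was solved by Kazakov and Boulatov \cite{Kaz,BK}, and bijectively by Bousquet-M\'elou and Schaeffer \cite{BMS}. It has a phase transition at $\nu=4$, where the counting exponent changes from $5/2$ to $7/3$.

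For the related models on triangulations, local limits were constructed in \cite{AMS,CT} and spin clusters were described in \cite{AM}. Scaling limits have recently been announced for critical FK--Ising maps, see \cite{OAI} and its companion preprints. To our knowledge, the scaling limit of the graph distance was not known at any non-critical $\nu>1$. The obstacle is that no bijection with labeled trees is known to record this distance. Our main result covers both phases.

\begin{theorem}\label{main}
Let $\nu>1$ with $\nu\neq4$, and let $\mathrm{unif}_n$ be the uniform measure on the vertices of $Q_n$. There is a constant $a_\nu\in(0,\infty)$ such that
\[\big(V(Q_n),\,a_\nu n^{-1/4}d_{Q_n},\,\mathrm{unif}_n\big)\xrightarrow[n\to\infty]{(d)}(\cS,D,\mathrm{Vol})\]
for the Gromov--Hausdorff--Prokhorov topology, where the limit is the standard Brownian sphere.
\end{theorem}

We deduce it from a coupling with a map whose distances are encoded by a tree.

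\begin{theorem}\label{coupling}
Let $\nu>1$ with $\nu\ne4$. There are a constant $\kappa\in(0,1]$ and random bipartite maps $G_n$, uniform given their face degrees, which can be coupled with $Q_n$ as follows. For every $\varepsilon>0$, with probability tending to $1$, the map $G_n$ is a submap of $Q_n$, every vertex of $Q_n$ is within distance $n^{1/5}$ of $G_n$, and
\[\max_{u,v\in V(G_n)}|d_{Q_n}(u,v)-\kappa\,d_{G_n}(u,v)|\le\varepsilon n^{1/4}.\]
\end{theorem}

The constants $\kappa$ and $a_\nu$ are not explicit, and the method does not apply to $\nu<1$.

The map $G_n$ is a gasket, in the spirit of \cite{BBG,AM}. It comes from an asymmetric variant of the Fortuin--Kasteleyn representation, and it is giant by a condensation phenomenon like that of \cite{BFSS}. The parts of $Q_n$ lying in the faces of $G_n$ create shortcuts. Curien and Le Gall \cite{CLG} showed that, in uniform triangulations, several local modifications of the distance only multiply it by a constant. Their method was adapted to other families in \cite{Leh,Car,Stu,AFL}. It uses an explicit skeleton decomposition, which we do not have for our gaskets.

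We look instead at the map from a point that moves forward on a geodesic. This viewpoint is due to Dieuleveut \cite{Die} and Mourichoux \cite{Mou}, who identified the local and scaling limits seen from such a point in uniform quadrangulations. As in \cite{Mou}, we use the maps with geodesic boundaries, or slices, that are encoded by subtrees. A long geodesic is bordered by fresh slices of any prescribed smaller scale. It follows that the mean cost per unit length is almost decreasing with the scale, and this forces a law of large numbers. That part of the proof uses no exact formula.

Section \ref{prelim} introduces gaskets, slices and the Brownian sphere. We find the giant gasket in Section \ref{giant}, and prove the law of large numbers in Section \ref{lln}. Section \ref{final} contains the proofs of the two theorems. The computations based on the exact solution are in Appendix \ref{app}.

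\section{Preliminaries}\label{prelim}

We fix $\nu>1$ with $\nu\neq4$, and set $c=1/\nu$. The letters $C,\delta$ denote positive constants that may change from line to line.

\subsection{Gaskets and fillings}

A \emph{decorated quadrangulation} is a quadrangulation with a spin configuration and a set of \emph{rigid} edges. Each rigid edge must have a minus sign on both sides. The weight is the product of a factor $t$ per face, a factor $1-c^2$ per rigid edge, and a factor $c$ per minus side of a non-rigid edge. Since $c^2+(1-c^2)=1$, summing over the rigid edges gives $t^nc^{2n-\mathrm{mono}(\sigma)}$. We may therefore view $Q_n$ as decorated.

A \emph{gasket} is a connected component of the graph formed by the non-rigid edges. It is a bipartite planar map. A \emph{filling} $F$ is a decorated quadrangulation with a simple rooted boundary and at least one inner face, in which the boundary edges are non-rigid and every inner edge touching the boundary is rigid. Only the inner side of a boundary edge counts in its weight. We write $2k(F)$ for its perimeter, $|F|$ for its number of inner faces, and $\mathrm{rad}(F)$ for the largest distance from a vertex to the boundary. Let $q_k=q_k(t)$ be the total weight of the fillings with $k(F)=k$.

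The content of each face of a gasket is a filling. Conversely, if we fill the faces of a bipartite map, that map is a gasket of the result. Weights multiply under this bijection. A face with a plus sign is always a filling by itself.

\subsection{Labeled trees and slices}

A \emph{labeled tree} is a finite plane tree with integer labels $\ell$ obeying the following rule. If a node $v_0$ has children $v_1,\dots,v_k$, then $\ell(v_i)\ge\ell(v_{i-1})-1$ for $1\le i\le k$, and $\ell(v_k)=\ell(v_0)$. There are $b_k=\binom{2k-1}{k}$ choices for these increments. In a \emph{filled tree} $T$, each node with $k\geq1$ children also carries a filling of perimeter $2k$. We write $|T|$ for the sum of the sizes of the fillings, and $N$ for their number. The root has label $0$ unless $T$ is a subtree.

List the nodes as $u_0,\dots,u_E$ in depth-first order. The labels go down by at most one at each step, and $\ell(u_E)=\ell(u_0)$. Set
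\[H=\ell(u_0)-\min\ell+1,\]
and append items $u_{E+1},\dots,u_{E+H}$ with $\ell(u_{E+i})=\ell(u_0)-i$. Join each item but the last to its successor, which is the first later item whose label is smaller by one. Then identify each internal node with its last child. This gives a planar map with an inner face of degree $2k$ for each node with $k\ge1$ children. The \emph{slice} $S(T)$ is obtained by inserting the fillings in these faces.

The slice is bounded by two paths of length $H$ from its top $u_0$ to its apex $u_{E+H}$. The \emph{left side} consists of the iterated successors of $u_0$, and the \emph{right side} is $u_E,\dots,u_{E+H}$. The \emph{depth} of a vertex $a$ on a side is $\ell(u_0)-\ell(a)$.

If $N\ge1$, gluing the two sides produces a decorated quadrangulation $Q$ with a marked gasket $G$. The gasket has $E$ edges and $V=E-N+2$ vertices. It comes with a marked vertex $v_*$, the apex, and a marked edge $e$, the first edge of the glued sides. This is the bijection of \cite{BDG}, in the form given in \cite{JS,Mar18}, between filled trees with $N\ge1$ and quadruples $(Q,G,e,v_*)$. Up to an additive constant, the labels are the distances to $v_*$ in $G$. The glued sides form a geodesic of $G$, which we call the \emph{seam} of $e$. Following successors gives, for $i\le j$,
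\begin{equation}\label{dcirc}
d_G(u_i,u_j)\le\ell(u_i)+\ell(u_j)-2\min_{i\le l\le j}\ell(u_l)+2.
\end{equation}

Let $T_v$ be the subtree of descendants of a node $v$. Then $S(T_v)$ is a submap of $S(T)$: its appended items are the iterated successors of the last node of $T_v$. The definition of successors gives the following rule.
\begin{quote}
\textbf{(S)} Let $h\le\ell(v)$. If no node before (resp.\ after) $T_v$ has a label $\le h$, then the part of the left (resp.\ right) side of $S(T_v)$ with labels $\le h$ lies on the left (resp.\ right) side of $S(T)$.
\end{quote}

\subsection{Random labeled trees}

Let $R=R(t)$ be the total weight of filled trees. It is the least solution of $R=1+\sum_kb_kq_kR^k$. When $R<\infty$, let $\bF$ be the random filling with law
\[\P(\bF=F)=\mathrm{weight}(F)\,\frac{b_{k(F)}R^{k(F)}}{R-1}.\]
Let $\mu$ be the measure on decorated quadrangulations which gives to one with $n$ faces its weight divided by $4n$. Let $\mu_n$ be the mass of those with $n$ faces. Finally, set
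\[\varpi=1\ \text{ if }\nu<4,\qquad\varpi=\tfrac12\ \text{ if }\nu>4.\]
The next proposition contains everything we need from the exact solution. It is proved in Appendix \ref{app}.

\begin{proposition}\label{exact}
There is $t_c>0$ such that the following holds at $t=t_c$.
\begin{enumerate}
\item We have $R<\infty$ and $\E[k(\bF)]=R/(R-1)$.
\item For some $\lambda>0$, we have $\E[e^{\lambda k(\bF)};|\bF|=n]\le Cn^{-5/2}$. Moreover,
\[m_k:=\E\big[|\bF|\ \big|\ k(\bF)=k\big]=e^{o(k)}.\]
\item Let $\theta\,\E|\bF|$ be the mean number of plus faces in $\bF$. If $\nu>4$, then $\theta>1/2$.
\item Set $B=(R-1)\E|\bF|$. The series $g(t)=R(t)/R(t_c)$ and $f(t)=\sum_nn(n+2)\mu_n(t/t_c)^n$ are algebraic. For some $a>0$, as $t\uparrow t_c$,
\[1-g(t)\sim a\sqrt{1-t/t_c},\qquad f(t_c)-f(t)\sim\frac{aB^2}{\varpi}\sqrt{1-t/t_c}.\]
\end{enumerate}
\end{proposition}

From now on $t=t_c$. Under $\P$, the filled tree $T$ has law $\mathrm{weight}/R$. Each node is a leaf with probability $1/R$, and otherwise carries an independent copy of $\bF$. Thus $T$ is a critical Bienaym\'e--Galton--Watson tree whose offspring law has exponential tails, with uniform labels. For every nonnegative function $\Phi$ that does not depend on the root,
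\begin{equation}\label{marking}
\int\sum_{G\text{ gasket of }Q}\Phi(Q,G)\,\mu(dQ)=R\,\E\Big[\frac{\Phi(Q,G)}{EV};N\ge1\Big].
\end{equation}

We use three standard facts. First, for $r\ge1$,
\begin{equation}\label{tails}
\P(E\ge r)\le Cr^{-1/2},\qquad\delta r^{-2}\le\P(H>r)\le Cr^{-2}.
\end{equation}
The second estimate follows from the convergence of forests of mobiles to the Brownian snake \cite{MM,Mie08}, which shows that $\P(H\le r)^{r^2}$ has a limit in $(0,1)$.

Second, the many-to-one formula describes the tree seen from a node at generation $i$. Its $i$ ancestors have independent size-biased numbers of children, and independent copies of $T$ hang from the node and from the other children of its ancestors. The labels along the ancestral line form a centered random walk whose steps have exponential tails.

Third, list the fillings of $T$ in a uniform random order. By the cycle lemma, a given list $(F_1,\dots,F_N)$ has probability
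\begin{equation}\label{cycle}
\frac{\P\big(\mathrm{Bin}(E+1,1-1/R)=N\big)}{E+1}\ \prod_{i=1}^N\P(\bF=F_i),\qquad E=\sum_ik(F_i).
\end{equation}
The first factor is at most $CN^{-3/2}$. It is at least $\delta_MN^{-3/2}$ when $|E-NR/(R-1)|\le M\sqrt N$.

We also need a lemma on coefficients. A \emph{trigonometric sequence} is a finite sum $p(n)=\sum_jC_j\omega_j^n$ with $|\omega_j|=1$. If $p$ is real and nonzero and $\liminf p\ge0$, then its Ces\`aro mean is positive, because $p$ is bounded and the mean of $p^2$ is positive.

\begin{lemma}\label{alg}
Let $\psi(t)=\sum_n\psi_n(t/t_c)^n$ be algebraic, with $\psi_n\geq0$ and $\psi(t_c)-\psi(t)=(a+o(1))\sqrt{1-t/t_c}$ for some $a\ge0$. Then $n^{3/2}\psi_n=p(n)+o(1)$, where $p$ is a trigonometric sequence with mean $a/(2\sqrt\pi)$.
\end{lemma}
\begin{proof}
Unless $\psi_n$ decays exponentially, \cite[Theorem VII.8]{FS} gives $\psi_n=n^{-\beta}(p(n)+o(1))$ for a nonzero trigonometric sequence $p$. Its mean is positive since $\psi_n\ge0$. Summing the series shows that $\beta\ge3/2$, that $a=0$ if $\beta>3/2$, and that the mean is $a/(2\sqrt\pi)$ if $\beta=3/2$.
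\end{proof}

\subsection{The Brownian sphere}

We use the following theorem of Marzouk \cite{Mar18,Mar22}.

\begin{theorem}\label{marzouk}
Consider uniform labeled trees with $E\to\infty$ edges and prescribed numbers of nodes of each degree. Assume that the empirical offspring law converges, together with its variance, to a law with mean $1$ and variance in $(0,\infty)$, and that the largest degree is $o(\sqrt E)$. Then, up to constants depending only on this variance:
\begin{itemize}
\item the height and label processes, divided by $E^{1/2}$ and $E^{1/4}$, converge jointly to the Brownian excursion and the head of the Brownian snake;
\item the map $G$, with distance $E^{-1/4}d_G$ and the uniform measure on vertices, converges to the Brownian sphere for the Gromov--Hausdorff--Prokhorov topology.
\end{itemize}
\end{theorem}

The measure $\mathrm{Vol}$ has full support. Let $x_*$ be sampled from it, and set $h=D(\cdot,x_*)$. The following description holds almost surely \cite{LG07,LGP,LG10}. There are continuous functions $\mathbf e,Z:[0,1]\to\mathbb R_+$, vanishing only at $0$ and $1$, and a continuous surjection $\mathbf p:[0,1]\to\cS$ with $h\circ\mathbf p=Z$. Write $s\sim_Zs'$ if $Z_s=Z_{s'}=\min_{[s\wedge s',s\vee s']}Z$, and define $\sim_{\mathbf e}$ in the same way.
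\begin{itemize}
\item[\textbf{(B1)}] We have $\mathbf p(s)=\mathbf p(s')$ if and only if $s\sim_{\mathbf e}s'$ or $s\sim_Zs'$. No time in $(0,1)$ has a nontrivial class for both relations.
\item[\textbf{(B2)}] The geodesics starting from $x_*$ are exactly the paths
\[\Gamma_s(r)=\mathbf p\big(\sup\{s'\le s:Z_{s'}=r\}\big),\qquad0\le r\le Z_s.\]
\end{itemize}
In particular, an interior point of such a geodesic has a unique geodesic to $x_*$.

\section{The giant gasket}\label{giant}

\subsection{Some estimates on distances}

\begin{lemma}\label{apriori}
For all $A,\varepsilon>0$ there is $K$ such that, outside an event of probability $O(n^{-A})$, the following holds whenever $1\le|T|\le n$.
\begin{enumerate}
\item Every node has at most $K\log n$ children.
\item The diameter of $G$ is at most $n^{1/4+\varepsilon}$.
\item We have $d_G\le K(d_Q+\log n)$ on $V(G)^2$.
\end{enumerate}
\end{lemma}
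\begin{proof}
The tree has at most $2n+1$ nodes, which gives the first point. By \cite{ADJ}, its height is at most $n^{1/2+\varepsilon}$, except with stretched exponentially small probability. The many-to-one formula and a Chernoff bound then show that all labels are at most $n^{1/4+\varepsilon}/10$ in absolute value. This gives the second point.

For the third point, join $u$ to $v$ by a shortest chain of faces of $G$ in which consecutive faces share a vertex. The faces are distinct and their number $j$ is at most $d_Q(u,v)$. If their degrees are $2k_1,\dots,2k_j$, then $d_G(u,v)\le L:=\sum_ik_i$.

Split the vertex shared by each pair of consecutive faces, so that these two faces merge. We obtain a connected bipartite planar map with a marked face of degree $2L$, which we root at the first split (anywhere if $j=1$). Given the $k_i$, there are at most $\prod_i(2k_i+1)$ ways to undo the operation. The total weight of such rooted maps, without the marked face, is at most $(4R)^L$, see \eqref{boltz}. Hence, for small $\lambda'>0$, the probability that some chain has $L\ge K(j+\log n)$ is at most
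\[Cn^2\sum_{j\ge1}e^{-\lambda'K(j+\log n)}\Big(\sum_k(2k+1)q_k(4R)^ke^{\lambda'k}\Big)^j.\]
The inner sum is finite by Proposition \ref{exact}, so it suffices to take $K$ large.
\end{proof}

\begin{lemma}\label{radius}
We have $\P(\mathrm{rad}(\bF)>n^{1/5})=o(1/n)$.
\end{lemma}
\begin{proof}
We first show that, for all $A,\varepsilon>0$,
\begin{equation}\label{diam}
\mu\big(Q\text{ has at most $n$ faces and diameter}>n^{1/4+3\varepsilon}\big)=O(n^{-A}).
\end{equation}
By \eqref{marking} and Lemma \ref{apriori}, we may assume that all gaskets have diameter at most $\rho=n^{1/4+\varepsilon}$ and face degrees at most $2K\log n$. Call \emph{cluster} a maximal set of faces of equal sign connected through edges. All the edges of a plus cluster lie in one gasket, so plus clusters have $d_Q$-diameter at most $\rho$. The law of the spins is invariant under a global flip, so we may assume the same for minus clusters. This proves \eqref{diam} for maps without a gasket.

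The faces along the boundary of a filling $F$ are connected to each other through rigid edges. Let the \emph{outer piece} of $F$ be the set of all faces connected to them in this way. It lies in one cluster. Consider the gaskets in the interior of $F$ that have an edge on the outer piece. Call \emph{children} of $F$ the fillings of their faces, except for the faces that contain the outer piece. Every face of $F$ lies in the outer piece or in exactly one child.

Given the outer piece and these gaskets, the children of $\bF$ are independent copies of $\bF$ conditioned on their perimeters. Therefore
\[\E\Big[\sum_{F'\text{ child of }\bF}m_{k(F')}\ \Big|\ k(\bF)=k\Big]\le m_k-1.\]
Set $m_*=\max_{k\le K\log n}m_k=n^{o(1)}$. The mean number of descendants at generation $i$, along lines where all half-perimeters are at most $K\log n$, is then at most $m_*(1-1/m_*)^i$. By \eqref{marking}, we may assume that no filling has descendants at generation $\lfloor n^\varepsilon\rfloor$. Each generation adds at most $2\rho$ to the distance from a fixed gasket, and \eqref{diam} follows.

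By Proposition \ref{exact}, we have $|\bF|\le n^{0.7}$ and $k(\bF)\le K\log n$ outside an event of probability $o(1/n)$, if $K$ is large. Insert such a filling $F$ in the unique face of a path with $k(F)$ edges. This injection gives a decorated quadrangulation with the same weight and size, and with diameter at least $\mathrm{rad}(F)$. Moreover $\P(\bF=F)\le n^C\,\mathrm{weight}(F)$. Since $0.7/4<1/5$, we conclude by applying \eqref{diam} with $n^{0.7}$ in place of $n$.
\end{proof}

\subsection{Coupling $Q_n$ with a labeled tree}

Let $\delta_n\to0$ be a sequence to be chosen. We say that a filled tree with $|T|=n$, or the corresponding gasket, is \emph{good} if:
\begin{itemize}
\item $N/n$ is within $\delta_n$ of $1/\E|\bF|$, and the proportion of plus faces is within $\delta_n$ of $\theta$;
\item the empirical law of the half-perimeters of the fillings is within $\delta_n$ of the law of $k(\bF)$, both in total variation and in its first two moments;
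\item every filling satisfies $k(F)\le\log^2n$, $|F|\le n^{0.7}$ and $\mathrm{rad}(F)\le n^{1/5}$.
\end{itemize}
For good trees, $E\sim Rn/B$ and $V\sim n/B$.

\begin{lemma}\label{good}
We have $\P(|T|=n)\ge\delta n^{-3/2}$. If $\delta_n\to0$ slowly enough, then
\[\P(|T|=n,\ T\text{ is not good})=o(n^{-3/2}).\]
\end{lemma}
\begin{proof}
We use \eqref{cycle}. Let $\bF_1,\bF_2,\dots$ be independent copies of $\bF$, and set $\Sigma_N=\sum_{i\le N}|\bF_i|$ and $\bar m=\E|\bF|$. The events $\{\Sigma_N=n\}$ are disjoint, and they are empty for $N>n$. Since $\P(|\bF|=1)>0$, the probability of their union tends to $1/\bar m$ by the renewal theorem. The law of large numbers for $\Sigma_N$ and Kolmogorov's maximal inequality for $\sum_ik(\bF_i)$ now give the lower bound.

Trees that are not good and have $N\ge n/(2\bar m)$ contribute at most $Cn^{-3/2}$ times the probability that, for some such $N$, we have $\Sigma_N=n$ and $(\bF_1,\dots,\bF_N)$ is not good. This probability tends to $0$ by the strong law of large numbers, Proposition \ref{exact} and Lemma \ref{radius}.

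Suppose now that $N<n/(2\bar m)$. The probability that $\Sigma_N=n$ with some term larger than $n/20$ is at most $CNn^{-5/2}$. Put $\beta=6(\log n)/n$. The inequality $e^x\le1+x+x^{1.4}e^x$ gives
\[\E\big[e^{\beta|\bF|};|\bF|\le n/20\big]\le1+\beta\bar m+o(1/n).\]
So the probability that $\Sigma_N=n$ with no such term is $O(n^{-3})$. Summing against $N^{-3/2}$ gives $O(n^{-2})$.
\end{proof}

We fix such a sequence $\delta_n$ and let $\P_n$ be the law of $T$ conditioned to be good with $|T|=n$. Under $\P_n$ the labeled tree is uniform given its degrees, so Theorem \ref{marzouk} applies. Given $(Q,G)$, the edge $e$ and the vertex $v_*$ are independent and uniform in $G$.

\begin{proposition}\label{tv}
Up to the choice of the root, the total variation distance between the law of the quadrangulation $Q_n$ and that of $Q$ under $\P_n$, both without decorations, tends to $0$.
\end{proposition}
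\begin{proof}
Given two gaskets, each lies in a filling of the other, and these two fillings cover the map. Hence there is at most one good gasket when $n$ is large. Let $\mathcal G$ be the event that $Q_n$ has one. By \eqref{marking} and Lemma \ref{good},
\[\mu_n\P(\mathcal G)\sim B^2n^{-2}\,\P(|T|=n).\]
The generating function of $|T|$ is $g$. By Proposition \ref{exact} and Lemma \ref{alg},
\[n^{7/2}\mu_n\big(\varpi-\P(\mathcal G)\big)=p(n)+o(1),\]
where $p$ is a trigonometric sequence with mean $0$.

On the other hand, the conditional probability of $\mathcal G$ given the undecorated map is at most $\varpi$ for large $n$. Indeed, when $\nu>4$, the event $\mathcal G$ forces a strict majority of plus faces, and the spins are symmetric. Thus $\liminf p\geq0$, so $p=0$. Since $\liminf n^{7/2}\mu_n>0$, we get $\P(\mathcal G)\to\varpi$. The conditional probability therefore converges to $\varpi$ in $L^1$, and conditioning on $\mathcal G$ changes the law of the undecorated map by $o(1)$.

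Finally, by \eqref{marking}, the law given $\mathcal G$ is $\P_n$ biased by $1/(EV)$. This bias is asymptotically constant.
\end{proof}

\section{A law of large numbers along the geodesic}\label{lln}

Write $d_S$ for the graph distance in the slice $S(T)$, fillings included. Given $\kappa\in[0,1]$, define
\[\Delta(T)=\max\Big\{\big|d_S(a,b)-\kappa|\ell(a)-\ell(b)|\big|:\ a,b\text{ on the same side of }S(T)\Big\}.\]
Comparing distances to the apex shows that, for $a$ and $b$ on either side,
\begin{equation}\label{across}
d_S(a,b)\ge\kappa|\ell(a)-\ell(b)|-2\Delta(T).
\end{equation}

\subsection{Unconditioned slices}

The next estimate should be compared with \eqref{tails}.

\begin{proposition}\label{slice}
There is $\kappa\in[0,1]$ such that $\P(\Delta(T)>r)=o(r^{-2})$ as $r\to\infty$.
\end{proposition}
\begin{proof}
We start with the left side. Set $Y_i=(H-i)^+$. Let $X_i\le Y_i$ be the $d_S$-distance from the apex to the vertex of the left side at depth $\min(i,H)$, and set $\kappa_i=\E X_i/\E Y_i$. From $i$ to $i+1$, both $X_i$ and $Y_i$ change by at most $\one_{\{H>i\}}$. By \eqref{tails},
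\begin{equation}\label{moments}
\delta/i\le\E Y_i\le C/i,\qquad\E Y_i^{3/2}\le C\sqrt i\ \E Y_i,\qquad|\kappa_{i+1}-\kappa_i|\le C/i.
\end{equation}

\emph{Step 1: cutting the side into smaller slices.} Fix integers $j<m\le j^2$. We explore $T$ in depth-first order and update a level $\rho$, which starts at $-m$. At the current node $v$ there are two cases.
\begin{itemize}
\item If $\ell(v)>\rho+j$, reveal its filling and the labels of its children. Stop the exploration if it has more than $\sqrt j$ children.
\item If $\ell(v)\le\rho+j$, \emph{select} $v$ and set $o(v)=\ell(v)-\rho$. Reveal all of $T_v$, and set $X(v)=X_{o(v)}(T_v)$ and $Y(v)=Y_{o(v)}(T_v)$. Decrease $\rho$ by $Y(v)$ and skip the descendants of $v$.
\end{itemize}
The parent of a selected node fell in the first case, so $j-\sqrt j\le o(v)\le j$. Given the past of the exploration, $T_v$ is a shifted copy of $T$.

All the nodes before the current one have labels greater than $\rho$. By (S), the last $Y(v)$ edges of the left side of $S(T_v)$ lie on the left side of $S(T)$. These segments follow one another, starting from depth $m$. They reach the apex unless the exploration is stopped.

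A stop can only happen on the event $\Omega$ that some node has more than $\sqrt j$ children. By \eqref{tails}, we have $\P(\Omega)\le\P(E\ge j^{100})+Cj^{100}e^{-\lambda\sqrt j}\le Cj^{-50}$, and then $\E[H\one_\Omega]\le Cj^{-25}$.

\emph{Step 2: convergence of $\kappa_i$.} The slices $S(T_v)$ are submaps of $S(T)$. Summing over the selected nodes, we get
\[\sum_vY(v)\le Y_m,\qquad X_m\le\sum_vX(v)+H\one_\Omega.\]
Moreover $\E\sum_vX(v)=\E\sum_v\kappa_{o(v)}Y(v)$. With \eqref{moments}, this gives
\[\kappa_m\le\kappa_j+Cj^{-1/2}\qquad\text{for }j<m\le j^2.\]
Iterating along $j,j^2,j^4,\dots$ extends the bound to every $m>j$. Hence $\limsup\kappa_i\le\liminf\kappa_i$, and $\kappa_i$ has a limit $\kappa$.

\emph{Step 3: concentration.} Take $j=\lceil\sqrt m\,\rceil$. The partial sums of $X(v)-\kappa_{o(v)}Y(v)$ form a martingale $M$. Set $\xi=2\sup|M|+2\max_vY(v)$. By the Burkholder--Davis--Gundy inequality and \eqref{moments},
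\[\E\,\xi^{3/2}\le C\,\E\sum_vY(v)^{3/2}\le C\sqrt j\ \E Y_m\le Cm^{-3/4}.\]
Since $\xi$ vanishes unless $H>m$, H\"older's inequality gives $\E\xi\le Cm^{-7/6}$. Therefore the variable
\[\eta=\xi+H\one_\Omega+Y_m\sup_{i\ge j-\sqrt j}|\kappa_i-\kappa|\]
has mean $o(1/m)$. For $a,b$ on the left side at depth at least $m$, we can cross the selected slices between them one after the other, and follow the side at both ends. This gives
\begin{equation}\label{upper}
d_S(a,b)\le\kappa|\ell(a)-\ell(b)|+\eta.
\end{equation}

In particular $X_m-\kappa Y_m\le\eta$. By Step 2, the mean of $X_m-\kappa Y_m$ is $o(1/m)$. It follows that $\E|X_m-\kappa Y_m|=o(1/m)$. Now go from depth $m$ to the apex through $a$ and $b$, and apply \eqref{upper} to the first and last parts of the path. We obtain
\[d_S(a,b)\ge\kappa|\ell(a)-\ell(b)|-2\eta-|X_m-\kappa Y_m|.\]
The contribution of the left side to $\Delta(T)$ is thus at most $2\eta+|X_m-\kappa Y_m|+4m$. By Markov's inequality, it exceeds $5m$ with probability $o(m^{-2})$.

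Exploring children in the reverse order gives the same result for the right side, with some constant $\kappa'$. The two sides have the same endpoints, so $\P(|\kappa-\kappa'|H>10m)=o(m^{-2})$. By \eqref{tails}, this forces $\kappa'=\kappa$.
\end{proof}

\subsection{Conditioning on the size}

\begin{proposition}\label{fixed}
Under $\P_n$, we have $n^{-1/4}\Delta(T)\to0$ in probability.
\end{proposition}
\begin{proof}
Fix $\varepsilon,\eta>0$, and set $i=\lfloor\varepsilon\sqrt n\rfloor$ and $r=\eta n^{1/4}$. By Proposition \ref{exact}, the variable $|T|$ is in the normal domain of attraction of the positive stable law of index $1/2$. By Gnedenko's local limit theorem, a sum of $l$ independent copies of $|T|$ takes any given value with probability at most $Cl^{-2}$.

In the many-to-one formula at generation $i$, at least $\delta i$ copies of $T$ hang from the ancestral line, except with probability $e^{-\delta i}$. Thus
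\[\P\big(|T|=n,\ \Delta(T_v)>r\text{ for some $v$ at generation }i\big)\le Ci^{-2}\,\P(\Delta(T)>r)=o(n^{-3/2}).\]
By Lemma \ref{good}, this event has vanishing probability under $\P_n$.

Let $v$ be the ancestor of $u_{\lfloor E/2\rfloor}$ at generation $i$. Consider the event that $v$ exists, and that $v$ and all the nodes outside $T_v$ have labels in $[-r,r]$. By Theorem \ref{marzouk}, its probability tends to $1$ when $n\to\infty$ and then $\varepsilon\to0$. It remains to check that $\Delta(T)\le C(\Delta(T_v)+r)$ on this event.

This is clear if $H\le r+2$. Otherwise, by (S), the two slices have the same sides below the label $-r-1$. This gives the upper bound on $d_S(a,b)$. Next, consider a path from a vertex $a$ on a side to the apex. If it does not stay in $S(T_v)$, it last enters $S(T_v)$ at a vertex which is on a side of $S(T_v)$ and has label at least $-r-1$. In both cases, its length is at least $\kappa(\ell(a)+H)-\Delta(T_v)-r-1$. Together with the upper bound and the triangle inequality, this gives the lower bound on $d_S(a,b)$.
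\end{proof}

\section{Proof of the main results}\label{final}

It remains to glue the sides of the slice. A path in $Q$ could gain length by crossing the seam many times. We rule this out by cutting along a second geodesic, which starts from a point with two geodesics to $x_*$.

\begin{lemma}\label{continuum}
Let $(\cS,D,x_*)$ satisfy \textup{(B1)} and \textup{(B2)}. Let $D'$ be a geodesic metric on $\cS$ with $D/K\le D'\le D$. Assume that the following holds for every point whose geodesic $\gamma$ to $x_*$ is unique, and for all $a,b\in\gamma$.
\begin{itemize}
\item[\textup{(U)}] We have $D'(a,b)\le\kappa|h(a)-h(b)|$.
\item[\textup{(L)}] Every path from $a$ to $b$ that meets $\gamma$ only at its endpoints has $D'$-length at least $\kappa|h(a)-h(b)|$.
\end{itemize}
Then $\kappa>0$ and $D'(\cdot,x_*)=\kappa h$.
\end{lemma}
\begin{proof}
By continuity, (U) holds on every geodesic to $x_*$. Hence $\kappa\ge1/K$ and $D'(\cdot,x_*)\le\kappa h$. Points with a unique geodesic are dense, so it is enough to prove the lower bound at such a point $x=\mathbf p(s)$. Write $\gamma=\Gamma_s$.

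Let $r\in(0,Z_s)$ be different from the countably many values of $Z$ at its local minima, and set $z=\gamma(r)$. We claim that
\begin{equation}\label{local}
D'(a,b)=\kappa|h(a)-h(b)|\quad\text{for all $a,b\in\gamma$ close enough to }z.
\end{equation}
Let $(s_-,s_+)$ be the component of $\{Z>r\}$ that contains $s$. By (B1), we have $\mathbf p^{-1}(z)=\{s_-,s_+\}$ and $s_-\not\sim_{\mathbf e}s_+$. So at one of these two times, $\mathbf e$ exceeds its minimum over $[s_-,s_+]$. The endpoints of an excursion of $\mathbf e$ that straddles this time, above a level between these two values, give $s_1\sim_{\mathbf e}s_2$ with $s_1\in(s_-,s_+)$ and $s_2\notin[s_-,s_+]$.

The point $u=\mathbf p(s_1)=\mathbf p(s_2)$ has two geodesics $\Gamma_{s_1}$ and $\Gamma_{s_2}$ to $x_*$. The first coincides with $\gamma$ around $z$, and the second avoids $z$. Followed from $u$, they are disjoint until they merge at a point $w$, and $h(w)<r$.

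Take $a,b\in\gamma$ with $h(a)\ge h(b)$, so close to $z$ that they lie on $\Gamma_{s_1}$ and that a $D'$-geodesic between them avoids $\Gamma_{s_2}$. Let $u'$ be the point of $\Gamma_{s_2}$ at a small distance $\varepsilon$ from $u$. Its unique geodesic to $x_*$ is the rest of $\Gamma_{s_2}$. Consider the path that goes from $u'$ back to $u$, follows $\Gamma_{s_1}$ to $a$, takes the $D'$-geodesic to $b$, and follows $\Gamma_{s_1}$ to $w$. By (U), and by (L) for the point $u'$,
\[\kappa\big(\varepsilon+h(u)-h(a)\big)+D'(a,b)+\kappa\big(h(b)-h(w)\big)\ge\kappa\big(h(u)-\varepsilon-h(w)\big).\]
Letting $\varepsilon\to0$ proves \eqref{local}.

Now let $P$ be a unit-speed $D'$-geodesic from $x$ to $x_*$. The function $\phi=h\circ P$ is Lipschitz. Let $I=P^{-1}(\gamma)$. Since $P$ is injective, \eqref{local} gives $|\phi'|=1/\kappa$ almost everywhere on $I$. By (L), the increment of $\phi$ over a component of the complement of $I$ is, in absolute value, at most $1/\kappa$ times the length of that component. Integrating $\phi'$ gives $h(x)\le D'(x,x_*)/\kappa$.
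\end{proof}

\begin{proof}[Proof of Theorem \ref{coupling}]
By Proposition \ref{tv}, we may work under $\P_n$. The bound $n^{1/5}$ is part of the definition of a good tree. We first show that
\begin{equation}\label{onepoint}
n^{-1/4}\max_{u\in V(G)}|d_Q(u,v_*)-\kappa\,d_G(u,v_*)|\longrightarrow0\quad\text{in probability}.
\end{equation}
For each edge $e'$ of $G$, let $T^{e'}$ be the tree that encodes $(Q,G,e',v_*)$. Since $e$ is uniform, Proposition \ref{fixed} provides $\varepsilon_n\to0$ such that, with high probability, all but $\varepsilon_nn$ edges satisfy $\Delta(T^{e'})\le\varepsilon_nn^{1/4}$. We call these edges \emph{regular}.

Use the Skorokhod representation theorem and extract a subsequence. We may then assume that, almost surely, this property and the conclusions of Lemma \ref{apriori} hold for large $n$. We may also assume that $(G,n^{-1/4}d_G,v_*)$, with its uniform measure, converges to a constant multiple of the Brownian sphere, still denoted by $(\cS,D,x_*)$.

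Fix a realization. Since $d_Q\le d_G$, every subsequence has a further subsequence along which $n^{-1/4}d_Q$ converges to a metric $D'$ on $\cS$, and $D/K\le D'\le D$. A geodesic of $Q$ between vertices of $G$ visits $G$ at least once every $\log^2n$ steps, so $D'$ is a geodesic metric. Let us check (U) and (L).

Let $x$ have a unique geodesic $\gamma$ to $x_*$. Since $\mathrm{Vol}$ has full support, there are regular edges converging to $x$. Their seams converge to $\gamma$. Distances in $Q$ are at most distances in the slice, so (U) holds.

For (L), take a path as in the statement, and remove two end pieces of diameter at most $\varepsilon$. What remains is at positive distance from $\gamma$. Choose a fine subdivision of it, approximate its points by vertices of $G$, and join consecutive vertices by geodesics of $Q$. By Lemma \ref{apriori}, these geodesics avoid the seam for large $n$. Extend the resulting path at both ends by shortest paths to the seam. It lifts to a path in the slice with endpoints on the sides. By \eqref{across}, the original path has $D'$-length at least $\kappa|h(a)-h(b)|-C\varepsilon$. This gives (L).

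Lemma \ref{continuum} now yields $\kappa>0$ and \eqref{onepoint}. Since $v_*$ is uniform, \eqref{onepoint} holds simultaneously for any fixed number of independent uniform vertices. If this number is large, they are $\varepsilon n^{1/4}$-dense in $G$ with probability close to $1$. As $d_Q\le d_G$, the estimate extends to all pairs of vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We work under $\P_n$. By Theorems \ref{coupling} and \ref{marzouk}, it only remains to compare the uniform measures on $V(Q)$ and $V(G)$.

Give mass $1$ to each leaf of $T$, and give to each internal node the number of inner vertices of its filling. This counts every vertex of $Q$ except $v_*$, and each mass is at most $n^{0.7}$. By the cycle lemma, the depth-first sequence of masses is a cyclic shift of an exchangeable sequence. Its partial sums are therefore uniformly within $o(n)$ of a linear function, in probability. The same is true of the number of leaves, which represent the vertices of $G$ other than $v_*$.

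We can thus couple a uniform vertex of $Q$ with a uniform vertex of $G$ so that the indices of their nodes differ by $o(n)$ with high probability. By \eqref{dcirc}, the convergence of the label process and the bound on the radii of the fillings, their distance is $o(n^{1/4})$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{exact}}\label{app}

In this appendix $t$ varies, and a dot denotes $t\,\partial_t$. Let $W_l$ be the total weight of decorated quadrangulations with an additional root face of degree $2l$, which has a plus sign and carries no factor $t$. Its boundary need not be simple, and $W_0=1$. Define $W_l^\bullet$ in the same way with a marked vertex, and $W_l^+$ with a marked inner plus face. Set $W(x)=\sum_lW_lx^{-2l-1}$, and similarly for $W^\bullet$ and $W^+$.

\paragraph{Known formulas.} Let $u$ be the power series in $t$, without constant term, defined by
\[\tau(u):=\frac{u}{(1+u)^2}-c^2u+\frac{c^2u^3}{3}=3(1-c^2)^2\,t,\]
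and set
\[\alpha=\frac1{c(1+u)},\qquad A^2=\frac{c(1-c^2)u}{\tau(u)},\qquad X(z)=A\Big(z+\frac\alpha z-\frac{u}{3z^3}\Big).\]
The disk, pointed disk and cylinder formulas of the two-matrix model (see \cite[Chapter 8]{Eyn}, and \cite{AB} for bijective proofs) state that, for $x=X(z)$ with $z$ large,
\begin{equation}\label{curve}
\begin{gathered}
W(x)=w(z):=\frac{X(z)-cX(1/z)}{1-c^2}-tX(z)^3,\\
W^\bullet(x)=\frac1{zX'(z)},\qquad W^+(x)=\frac{tA^4(z^4+2\alpha z^2)}{zX'(z)}-tx^3.
\end{gathered}
\end{equation}
The equations for $u,\alpha,A$ express the condition $w(z)=1/X(z)+O(z^{-3})$.

By the gasket decomposition, $W_l$ is also the disk partition function of bipartite maps with face weights $q_k$. Set $\varphi(r)=\sum_kb_kq_kr^k$. Such maps with a marked vertex have total weight $\binom{2l}{l}R^l$, and when $R<\infty$,
\begin{equation}\label{boltz}
W_l=\binom{2l}{l}\int_0^Rr^l(1-\varphi'(r))\,dr\le(4R)^l,\qquad\frac{\partial W_l}{\partial q_k}=\frac{l}{l+k}\binom{2l}{l}b_kR^{l+k}.
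\end{equation}
We refer to \cite[Chapter 3]{Cur} for these formulas.

\paragraph{Branch points.} We compute
\[\tau'(u)=\frac{(1-u)\big(1-c^2(1+u)^4\big)}{(1+u)^3}.\]
Its first positive zero is $u_c=\min(1,\sqrt\nu-1)$, and this zero is simple because $\nu\ne4$. Let $t_c$ be the corresponding value of $t$. Then $u$ is analytic on $[0,t_c)$, and $u_c-u$ is equivalent to a positive multiple of $\sqrt{t_c-t}$. By Pringsheim's theorem, the series $W_l,W_l^\bullet,W_l^+$ converge on $[0,t_c]$, and \eqref{curve} holds there. In particular $2R\le W_1^\bullet<\infty$.

The zeros of $X'$ solve $z^4-\alpha z^2+u=0$. For $0<u\le u_c$ we have $\alpha\ge1+u\ge2\sqrt u$, and one of these inequalities is strict because $\nu\neq4$. So there are two distinct positive zeros $z_2<z_1$. The function $X$ increases from $-\infty$ to $x_2=X(z_2)$ on $(0,z_2)$, decreases to $x_1=X(z_1)>0$ on $(z_2,z_1)$, and then increases to $+\infty$. At $t=t_c$,
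\begin{equation}\label{phases}
z_1=1,\ z_2^2=u_c\quad\text{if }\nu<4,\qquad\qquad u_c=1,\ z_1z_2=1\quad\text{if }\nu>4.
\end{equation}

As $x\to\infty$, the equation $X(z)=x$ has one large root and three roots of order $x^{-1/3}$. The expansion of $w$ shows that it takes four distinct values at these roots. By algebraicity, the values are distinct for all but finitely many $x$. Hence $w$, viewed as a function of $x$, is genuinely branched at $z_1$ and at $z_2$.

\paragraph{Proof of point 1.} By Pringsheim's theorem, the radius beyond which $W(x)$ converges is $x_1$. Comparing with \eqref{boltz} gives $4R=x_1^2$ for $0<t\le t_c$. Formula \eqref{boltz} also gives
\begin{equation}\label{subcrit}
\frac{(l+1)W_l}{\binom{2l}{l}R^l}\xrightarrow[l\to\infty]{}R\big(1-\varphi'(R)\big).
\end{equation}
At $t_c$, we have $X'(1/z_1)=0$ by \eqref{phases}, so $w'(z_1)=0$. Therefore $W'(x)=w'(z)/X'(z)$ stays bounded as $x\downarrow x_1$. By \eqref{subcrit}, this forces $\varphi'(R)=1$, which is point 1.

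\paragraph{Proof of point 2.} Set $U(x)=\sum_kq_kx^{2k-1}$. For real $|x|<x_2$, let $\zeta(x)$ be the root of $X(z)=x$ in $(0,z_2)$. Another root is $-\zeta(-x)$. Call $z_+$ and $z_-$ the two remaining roots, which merge at $z_1$ when $x=x_1$. We claim that
\begin{equation}\label{pot}
U(x)=x-w(z_+)-w(z_-),\qquad 0<t\le t_c,\quad|x|<x_2.
\end{equation}
The right side is symmetric in $z_\pm$. It is therefore real-analytic in $(x,u)$ on this domain, including near $u=u_c$.

A filling of perimeter $2k$ has at least $k-1$ faces. So, for small $t$, the series $U$ converges in a disk of radius larger than $x_1$. Tutte's equation for maps with face weights $q_k$ reads $W^2-(x-U)W+P=0$, where $P$ is analytic in that disk. The two solutions of this equation near $x_1$ are the two branches $w(z_\pm)$, which proves \eqref{pot} for small $t$. We extend it to the whole domain by Pringsheim's theorem, applied first to each $q_k(t)$ and then to $U(x)$.

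The sum of $w$ over all four roots is a polynomial in $x$, and $w(\zeta(x))$ is branched at $x_2$. Hence the radius of convergence of $U$ is exactly $x_2$. In particular $x_2$ is nonincreasing in $t$.

By Euler's formula, $W_l^\bullet=(l+1)W_l+\dot W_l$. In other words, $\dot W=W^\bullet-\frac12(W-xW')$. Summing this identity over the two branches at $x_1$ gives
\[\dot U(x)=\tfrac12\big(xU'(x)-U(x)\big)-\frac{d}{dx}\log(z_+z_-).\]
Fix $x$ between the values of $x_1$ and $x_2$ at $t_c$. Then $\dot U(x)$ is an algebraic function of $t$ with nonnegative coefficients, and it is analytic in $u$ at $u_c$. Lemma \ref{alg} gives $t_c^n[t^n]U(x)=O(n^{-5/2})$. Since $x^2>4R$, this is the first assertion of point 2.

Let $q_k^-$ be $q_k$ without the contribution of the single plus face. Glue two fillings counted by $q_k^-$ and $q_l^-$ to opposite sides of a new minus face, along rigid edges, and root the result on that face. This injection gives $q^-_{k+l}\ge\delta q^-_kq^-_l$. By Fekete's lemma, $q_k^{1/k}\to x_2^{-2}$. Since $\dot U(x)<\infty$ for all $x<x_2$, we get $m_k=\dot q_k/q_k=e^{o(k)}$.

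\paragraph{Proof of point 3.} Let $t=t_c$ and $s=z_2^2/z_1^2\in(0,1)$. Then
\[u=sz_1^4,\qquad\alpha=(1+s)z_1^2,\qquad x_1=2Az_1(1+s/3),\qquad X''(z_1)=2A(1-s)/z_1.\]
Note that $B=\sum_kb_k\dot q_kR^k$. By \eqref{boltz} and \eqref{subcrit}, we have $W_l^\bullet\sim B\binom{2l}{l}R^l$. In the same way, $W_l^+\sim\theta B\binom{2l}{l}R^l$. So $B$ and $\theta B$ are the limits of $\sqrt{x^2-x_1^2}\,W^\bullet(x)$ and $\sqrt{x^2-x_1^2}\,W^+(x)$ as $x\downarrow x_1$. By \eqref{curve},
\begin{equation}\label{Btheta}
B^2=\frac{x_1}{z_1^2X''(z_1)}=\frac{1+s/3}{1-s},\qquad\theta=tA^4z_1^4(3+2s).
\end{equation}
We have $tA^4=c^2u^2/(3\tau(u))$. If $\nu>4$, this equals $1/(3\alpha^2-2)$ and $z_1^4=1/s$. Therefore
\[\theta=\frac{3+2s}{3+4s+3s^2}>\frac12.\]

\paragraph{Proof of point 4.} By spin symmetry, the root face has a plus sign for exactly half of the total weight. Hence $f(t)=tW_2^\bullet/2$. By \eqref{curve}, $W_2^\bullet$ is the constant term of $X(z)^4$, so
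\[f=tA^4\Big(3\alpha^2-\frac{2u}3\Big)=\frac1{\tau(u)}\Big(\frac{u^2}{(1+u)^2}-\frac{2c^2u^3}9\Big).\]
The derivative of the last parenthesis is $(\tau-u\tau')/u$. Thus $df/du=1/u$ at $u_c$.

The function $R=x_1^2/4$ is also algebraic, and it is analytic in $u$ at $u_c$. At that point $d\log A^2/du=1/u$ and $d\alpha/du=-\alpha/(1+u)$. Since $X'(z_1)=0$, we may differentiate $x_1$ with $z_1$ held fixed, and we find
\[\frac{d\log R}{du}=\frac1u\cdot\frac{1-us}{(1+u)(1+s/3)}>0.\]
So $f$ and $g$ both have square-root expansions at $t_c$. By \eqref{Btheta},
\[B^2\,\frac{d\log R/du}{df/du}=\frac{1-us}{(1+u)(1-s)}.\]
By \eqref{phases}, we have $s=u$ if $\nu<4$, and $u=1$ if $\nu>4$. The ratio equals $1$ in the first case and $1/2$ in the second. It is therefore equal to $\varpi$, which proves point 4.\qed

\end{document}
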